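\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\reals}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}

\begin{document}

\title[Near equality, uniformly in the dimension]
{Near Equality in the Brunn-Minkowski Inequality, Uniformly in the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If Borel sets $A,B\subset\reals^d$ of equal measure satisfy
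$|A+B|^{1/d}\le(2+\delta)|A|^{1/d}$, then some translate of $B$ meets $A$ in a set of
measure at least $(1-\eps)^d|A|$. Here $\eps$ tends to zero with $\delta$ and does not
depend on $d$. The Pr\'ekopa-Leindler inequality is stable in the same sense.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the structure of sets with small sumsets in Euclidean spaces of large
dimension. For nonempty Borel sets $A,B\subset\reals^d$, write
$A+B=\{a+b: a\in A,\ b\in B\}$. The Brunn-Minkowski inequality is
\begin{equation}\label{BM} |A+B|^{1/d}\ge|A|^{1/d}+|B|^{1/d}. \end{equation}
Christ \cite{christ2,christd} showed that sets of comparable measure for which the two sides
agree up to a factor $1+\delta$ are close to homothetic convex sets. Figalli and Jerison
\cite{FJ} obtained a rate, and Figalli, van Hintum and Tiba \cite{FHT} obtained the optimal rate.

In these theorems $\delta$ must be small as a function of $d$. For $|A|=|B|$, control of the
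convex hulls is possible exactly in the range $|A+B|<(2^d+1)|A|$ \cite{HK}, where $\delta$ is
exponentially small. But \eqref{BM} contains no dimensional constant, and one may ask what near
equality implies when $\delta$ is fixed and $d$ is arbitrary. The sumset is then allowed to be
exponentially larger than its minimum. We show that the two sets must still be near translates of
one another, when size is measured as in \eqref{BM}.

\begin{theorem}\label{thm:sets}
For every $\eps>0$ there exists $\delta>0$ such that the following holds in every dimension $d$.
Let $A,B\subset\reals^d$ be Borel sets with $0<|A|=|B|<\infty$. If
\[ |A+B|^{1/d}\le(2+\delta)|A|^{1/d}, \]
then there exists $v\in\reals^d$ for which
\[ |A\cap(B+v)|^{1/d}\ge(1-\eps)|A|^{1/d}. \]
\end{theorem}

This is the case $f_1=\mathbf 1_A$, $f_2=\mathbf 1_B$, $F=\mathbf 1_{(A+B)/2}$ of a result for the
Pr\'ekopa-Leindler inequality, whose stability in each fixed dimension was settled in \cite{FHT2}.

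\begin{theorem}\label{thm:PL}
For every $\eps>0$ there exists $\delta>0$ such that the following holds in every dimension $d$.
Let $f_1,f_2,F:\reals^d\to[0,\infty)$ be integrable, with $\int f_1=\int f_2=1$ and
$F(\frac{x+y}2)\ge\sqrt{f_1(x)f_2(y)}$ for all $x,y$. If $\int F\le e^{\delta d}$, then there
exists $v\in\reals^d$ for which
\[ \int\sqrt{f_1(x+v)f_2(x)}\,dx\ge e^{-\eps d}. \]
\end{theorem}

The other half of Christ's conclusion, closeness to a convex set, is false in this regime.
For large $N$ let
\begin{equation}\label{example}
A=B=\big([0,1]+\{N,2N,\dots,N^2\}\big)\times[0,1]^{d-1}.
\end{equation}
Then $|A|=N$ and $|A+A|\le2^{d+1}|A|$, so $\delta=O(1/d)$. Every convex set $C$ satisfies
$|A\cap C|\le1+|C|/N$, and $N$ can be arbitrarily large in terms of $d$. Products of such examples
show that a pair as in Theorem~\ref{thm:sets} can contain progressions of rank proportional to
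$\delta d$, at any scales. Thus the theorem cannot be obtained by reduction to convex sets, and
most of the proof is spent in aligning the arithmetic structures of $A$ and $B$.

For convex bodies, stability with polynomial dependence on $d$ is established in \cite{FMP,KM}, and
Eldan and Klartag \cite{EK} found weaker forms of stability which improve as $d$ grows. Dar's
conjecture \cite{dar} would give $\eps=O(\delta^{1/2})$ for convex bodies. We know of no earlier
stability theorem for general sets in which $\delta$ is independent of $d$. Our result has two
limitations. The argument is by contradiction and gives no rate for $\eps$. Also, the assumption
of equal measures is used in an essential way, in Step Six.

The proof is carried out with entropy. We add Gaussian noise of variance $r$ and observe the
apparent dimension of the sets as $r$ varies, in the spirit of Hochman \cite{hochman}. After a linear
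change of variables, this dimension falls from nearly $d$ to nearly $0$ within a bounded range of
scales (Step One). For convex bodies this is a form of Milman's theorem on $M$-ellipsoids
\cite{milman}. Within that range the two sets look like $P+K$ and $Q+K$ with a common $K$, while
$P+Q$ is hardly larger than $P$ (Steps Two and Three). Steps Four through Six control the structure
at finer scales, and Step Seven produces the translation. Other borrowed ideas are credited where
they are used.

\begin{notation}
All random vectors have finite second moments. We write $h$ for differential entropy, equal to
$-\infty$ if there is no density, and $I$ for mutual information. The letters $G,G'$ denote standard
Gaussian vectors, each independent of everything introduced before it. We put
\[ U_r=U+\sqrt r\,G,\qquad \gamma(r)=h(\sqrt r\,G)=\tfrac d2\log(2\pi er), \]
using independent noises for different $U$ or $r$ unless a coupling is specified. For matrices,
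$\|\cdot\|$ is the Hilbert-Schmidt norm, and functions of symmetric matrices are defined spectrally.
\end{notation}

\section{Two reductions}

For jointly distributed $U,V$ with finite entropies, define
\[ \D(U,V)=h\big(\tfrac12(U+V)\big)-\tfrac12h(U)-\tfrac12h(V), \]
and let $\D^*(U,V)$ be the supremum of this quantity over all couplings. By McCann's displacement
convexity theorem \cite{mccann}, the optimal coupling for the quadratic cost satisfies
$h(tU+(1-t)V)\ge th(U)+(1-t)h(V)$ for $0<t<1$. Applying this to suitable dilates of $U$ and $V$
gives, for the same coupling,
\begin{equation}\label{mccann}
\D(U,V)\ge d\log\cosh\frac{h(U)-h(V)}{2d}\ge0.
\end{equation}
Optimal couplings can be chosen to depend measurably on parameters \cite[Corollary 5.22]{villani}.

\begin{theorem}\label{thm:ent}
For every $\eps>0$ there exists $\delta>0$ such that the following holds in every dimension $d$.
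If $X,Y$ have bounded, compactly supported densities on $\reals^d$ and $\D^*(X,Y)\le\delta d$,
then $I(Y;X-Y)\le\eps d$ for some coupling of $X$ and $Y$.
\end{theorem}

This implies Theorem~\ref{thm:PL}. After truncating, renormalizing and doubling $\delta$, we may
assume that $f_1,f_2$ are bounded and compactly supported. Let $X,Y$ have these densities. If the
midpoint $Z$ of a coupling has a density, then by Jensen's inequality
\[ h(Z)\le\log\textstyle\int F-\E\log F(Z)\le\delta d+\tfrac12h(X)+\tfrac12h(Y). \]
So Theorem~\ref{thm:ent} applies. For the coupling which it provides, the same inequality, used
conditionally on $X-Y$, gives
\begin{align*}
\log\sup_v\int\sqrt{f_1(x+v)f_2(x)}\,dx&\ge h(Y\mid X-Y)-\tfrac12h(X)-\tfrac12h(Y)\\
&\ge-\eps d-\tfrac12|h(X)-h(Y)|.
\end{align*}
The last term is $O(\delta^{1/2}d)$ by \eqref{mccann}.

The second reduction is to sequences. If Theorem~\ref{thm:ent} is false, there are $\eps>0$ and a
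sequence of pairs $(X,Y)$, in dimensions $d=d_n$ and with $\delta=\delta_n\to0$, such that every
coupling has $I(Y;X-Y)>\eps d$. We fix such a sequence and suppress the index $n$. The symbol $o(d)$
denotes a quantity whose ratio to $d$ tends to zero as $n\to\infty$; it is not assumed that
$d\to\infty$. In such statements the parameters $a,b,c,r,s,m,N,\theta$ are held fixed unless the
contrary is stated.

\section{Localization}

We first collect some facts about entropy. Here $\F$ denotes any collection of random variables.
If $Z$ is independent of $V$ given $\F$, then $I(V;U\mid\F)\le I(V;U\mid Z,\F)$; we call this
\emph{adjoining} $Z$. Gaussians maximize entropy, so
\begin{equation}\label{maxent}
h(U)\le\gamma\big(\E|U|^2/d\big)\le\gamma(r)+\frac{\E|U|^2-rd}{2r}.
\end{equation}
Hence if $V$ is a function of $\F$, and the noise in $U_r$ is independent of $(U,Z,\F)$, then
\begin{equation}\label{channel}
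I(Z;U_r\mid\F)\le\E|U-V|^2/(2r).
\end{equation}
Computing $I(U;V)$ in two ways gives
\begin{equation}\label{bayes}
h(U\mid V)\le h(U)+h(V-U)-h(V),\quad\text{with equality if }V=U_r.
\end{equation}
For independent $U^1,\dots,U^m$ we have the Shannon-Stam inequality
\begin{equation}\label{EPI}
h\big(m^{-1/2}\textstyle\sum_iU^i\big)\ge m^{-1}\sum_ih(U^i).
\end{equation}
The next two lemmas are essentially contained in \cite{PW} and \cite{KoMa}, respectively.

\begin{lemma}\label{lem:cont}
If $\E|U-V|^2\le\theta^2rd$, then $|h(U_r\mid\F)-h(V_r\mid\F)|\le(\theta+\theta^2)d$.
\end{lemma}

\begin{proof}
Use the same noise for both. Let $e^{-\psi}$ be the conditional density of $V_r$. Then
$\nabla^2\psi\le\Id/r$ and $\E|\nabla\psi(V_r)|^2\le d/r$. By Taylor's theorem,
$h(U_r\mid\F)\le\E\psi(U_r)\le\E\psi(V_r)+\theta d+\theta^2d/2$. Now exchange $U$ and $V$.
\end{proof}

For independent $U,V$ with $h(U)$ finite, define the \emph{excess}
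\[ e(V,U)=h(U+V)-h(U)=I(V;U+V). \]
It is small when $V$ acts as an almost period of $U$. If $U,V$ are independent given $\F$, we
define $e(V,U\mid\F)$ in the same way.

\begin{lemma}\label{lem:excess}
For independent $U,V,Z$, and likewise conditionally,
\begin{gather*}
e(V,U+Z)\le e(V,U),\qquad e(V+Z,U)\le e(V,U)+e(Z,U),\\
e(\pm V,U)\le e(V,Z)+e(Z,U).
\end{gather*}
\end{lemma}

\begin{proof}
The first inequality is data processing. Since $e(V,U)\le e(V+Z,U)=e(V,U+Z)+e(Z,U)$, it implies
the second, and the third with the plus sign. Finally,
\[ I(V;U-V)\le I(V;U+Z,V+Z)\le h(U+Z)+h(V+Z)-h(U)-h(Z). \qedhere\]
\end{proof}

Conditioning on $U_r$ localizes $U$ with a Gaussian weight. As in Maurey's argument \cite{maurey},
the uniform convexity of that weight yields a transportation cost.

\begin{lemma}\label{lem:loc}
Let $U,V$ have finite entropies. Any coupling of $U_r$ with $V_r$ extends to a coupling of $(U,U_r)$
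with $(V,V_r)$ such that $U$ is independent of $V_r$ given $U_r$, $V$ is independent of $U_r$ given
$V_r$, and
\[ \D(U,V)\ge\D(U_r,V_r)+\frac1{8r}\E|(U_r-U)-(V_r-V)|^2. \]
\end{lemma}

\begin{proof}
Given $(U_r,V_r)$, couple the law of $U$ given $U_r$ optimally with the law of $V$ given $V_r$.
Let $Z=\frac12(U+V)$ and $Z'=\frac12(U_r+V_r)$. By \eqref{mccann} and \eqref{bayes},
\[ \tfrac12h(U\mid U_r)+\tfrac12h(V\mid V_r)\le h(Z\mid Z')\le h(Z)+h(Z'-Z)-h(Z'). \]
Thus $\D(U,V)\ge\D(U_r,V_r)+\gamma(r)-h(Z'-Z)$. Conclude by \eqref{maxent} and the identity
$\E|Z'-Z|^2=rd-\frac14\E|(U_r-U)-(V_r-V)|^2$.
\end{proof}

In particular $\D^*(X_r,Y_r)\le\delta d$. Together with \eqref{mccann}, this shows that uniformly
in $r\ge0$,
\begin{gather}
h(Y_r)=h(X_r)+o(d),\label{same}\\
h(U+V)\le h(X_r)+d\log2+o(d)\quad\text{for every coupling $(U,V)$ of $X_r,Y_r$}.\label{upper}
\end{gather}
We use \eqref{same} from now on without comment.

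\section{Step One: Normalization}

Let $p_r$ be the density of $X_r$, and let $J_r$ be its Fisher information matrix. Define the
random matrix
\[ \Gamma_r=r^{-1}\operatorname{Cov}(X\mid X_r)=\Id+r\nabla^2\log p_r(X_r)\ge0, \]
and put $\Theta_r=\E\Gamma_r$. We recall the standard identities
\begin{equation}\label{debruijn}
\frac{d}{dr}h(X_r)=\tfrac12\tr J_r,\qquad rJ_r=\Id-\Theta_r,\qquad
r^2\frac{dJ_r}{dr}=-\E(\Gamma_r-\Id)^2.
\end{equation}
They imply that $0\le\Theta_r\le\Id$ and
\begin{equation}\label{ode}
r\,\frac{d\Theta_r}{dr}=\E(\Gamma_r^2-\Gamma_r).
\end{equation}

Consider $h(X+\Sigma^{1/2}G)-\frac14\log\det\Sigma$ as a function of a positive definite matrix
$\Sigma$, with eigenvalues $\lambda_i$. The orthogonal projections of $X$ have uniformly bounded
densities. So the chain rule bounds this function below by $\frac14\sum|\log\lambda_i|-C_X$, and it
attains a minimum. There the Fisher matrix of $X+\Sigma^{1/2}G$ equals $\frac12\Sigma^{-1}$.
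Applying $\Sigma^{-1/2}$ to both $X$ and $Y$ affects neither hypothesis nor conclusion, so we may
assume that
\begin{equation}\label{position} \Theta_1=\tfrac12\Id. \end{equation}

The derivative of $h(X_r)/d$ with respect to $\log r$ lies in $[0,\frac12]$. After passing to a
subsequence,
\begin{equation}\label{limit}
d^{-1}\big(h(X_r)-h(X_1)\big)\to\Phi(r)\quad\text{locally uniformly on }(0,\infty).
\end{equation}
Here $\Phi$ is nondecreasing and $\Psi(r)=\Phi(r)-\frac12\log r$ is nonincreasing.

\begin{proposition}\label{prop:window}
The limits $\Phi(0+)$ and $\Psi(\infty)$ are finite.
\end{proposition}

The proof uses the method of Eldan and Mikulincer \cite{EM}, which Klartag and Lehec \cite{KL}
applied to convex bodies, together with correlated Brownian motions in the manner of Borell
\cite{borell}. Time $\tau$ runs over $[0,b]$, and $r=b-\tau$.

\begin{lemma}\label{lem:EM}
Let $B$ be a Brownian motion in $\reals^{2d}$, and let $M,O$ be adapted $d\times2d$ matrices with
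$OO^{\mathsf T}=\Id$. Let $Z=Z^0+bv+\int_0^bM\,dB$, where $Z^0,v$ are measurable at time $0$ and
$h(Z^0)$ is finite. Then
\[ 2h(Z^0)-2h(Z)\le b\,\E|v|^2+\int_0^b\E\|M-O\|^2\,\frac{dr}r. \]
\end{lemma}

\begin{proof}
Assume that the right side $\mathcal E$ is finite. The process $\tilde B=\int O\,dB$ is a Brownian
motion, and $Z-Z^0=\tilde B(b)+\int_0^bw\,d\tau$, where $w(\tau)=v+\int_0^\tau r^{-1}(M-O)\,dB$.
Moreover $\int_0^b\E|w|^2\,d\tau=\mathcal E$. Adding an adapted drift $w$ to a Brownian motion gives
a law whose entropy relative to Wiener measure is at most $\frac12\int\E|w|^2$ \cite{lehec}.
Applied to the endpoint, conditionally on $Z^0$, this says that
\[ \gamma(b)+\frac{\E|Z-Z^0|^2-bd}{2b}-h(Z\mid Z^0)\le\mathcal E/2. \]
Now use \eqref{maxent} and \eqref{bayes}.
\end{proof}

\begin{lemma}\label{lem:gamma}
Let $0<a<b$ and $E_r=(\Gamma_r-\Id)_+$. Then
\[ \int_a^b\E\|E_r\|^2\,\frac{dr}r=o(d),\qquad
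\int_a^b\E\|\Gamma_r-\Theta_r\|^2\,\frac{dr}r\le8d+o(d). \]
\end{lemma}

\begin{proof}
Start from $X_b$ and solve $d\xi=\nabla\log p_r(\xi)\,d\tau+dB^X$. This is the time reversal of the
heat flow, so $\xi(\tau)$ has the law of $X_r$. The bounded martingale $\xi+r\nabla\log p_r(\xi)$ has
differential $\Gamma_r\,dB^X$. Hence the endpoint is
\[ X=X_b+b\nabla\log p_b(X_b)+\int_0^b\Gamma_r\,dB^X. \]
Since $h(X)\le h(X_r)$ for all $r$, \eqref{debruijn} gives
\begin{equation}\label{energy}
b\tr J_b+\int_0^b\E\|\Gamma_r-\Id\|^2\,\frac{dr}r\le2h(X_b)-2h(X).
\end{equation}
Do the same for $Y$, using primes, and put $S=\frac12(\Gamma+\Gamma')$ and
$D=\frac12(\Gamma-\Gamma')$.

We will couple the two processes in two ways. In each, a multiple $Z$ of $X+Y$ has the form in
Lemma~\ref{lem:EM}, where $Z^0$ is the same multiple of $X_b+Y_b$, and
\begin{equation}\label{start}
2h(Z^0)\ge h(X_b)+h(Y_b),\qquad 2\E|v|^2\le\tr(J_b+J_b').
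\end{equation}
That lemma and \eqref{energy} then yield
\begin{equation}\label{gain}
\int_0^b\E\big(\|S-\Id\|^2+\|D\|^2-\|M-O\|^2\big)\frac{dr}r\le2h(Z)-h(X)-h(Y).
\end{equation}

First couple $X_b,Y_b$ optimally and let $Z=\frac12(X+Y)$, so that \eqref{start} holds by
\eqref{mccann}. Let $C=\max(S,\Id)^{-1}$ for $r\ge a$ and $C=\Id$ for $r<a$, and let
\[ dB^X=C\,dB^1+\sqrt{\Id-C^2}\,dB^2,\qquad dB^Y=C\,dB^1-\sqrt{\Id-C^2}\,dB^2. \]
For $r\ge a$ this system has continuous coefficients of linear growth, so it has a weak solution.
Each of $B^X,B^Y$ is a Brownian motion. We have $M=(SC,\,D\sqrt{\Id-C^2})$, and we take $O=(\Id,0)$.
The integrand in \eqref{gain} is nonnegative for $r<a$, and we obtain
\[ \int_a^b\E\big(\|(S-\Id)_+\|^2+\|DC\|^2\big)\frac{dr}r\le2\delta d. \]
Let $\Pi$ be the spectral projection of $S$ onto $(2,\infty)$. Since $-S\le D\le S$, we have
$\|\Pi D\Pi\|\le\|\Pi S\Pi\|$. Therefore
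\[ \|D\|^2\le2\|D(\Id-\Pi)\|^2+\|\Pi D\Pi\|^2\le8\|DC\|^2+4\|(S-\Id)_+\|^2. \]
As $\|E\|$ is the distance from $\Gamma=S+D$ to the set of matrices $\le\Id$, we have
$\|E\|\le\|(S-\Id)_+\|+\|D\|$. This proves the first assertion, and its analogue for $E'$.
By Cauchy-Schwarz, also $\int_a^b\E\tr(E+E')\,dr/r=o(d)$.

Next run the two processes independently and let $Z=(X+Y)/\sqrt2$. Now \eqref{start} holds by
\eqref{EPI} and because $\nabla\log p_b(X_b)$ has mean zero. The right side of \eqref{gain} is at most
$(\log2+2\delta)d\le d$. With respect to the Brownian motions $(B^X\pm B^Y)/\sqrt2$ we have $M=(S,D)$.
Put $\hat D=\frac12(\min(\Gamma,\Id)-\min(\Gamma',\Id))$. Take $O=(\sqrt{\Id-F^2},F)$, where
$F=\hat D/2$ for $r\ge a$ and $F=0$ otherwise. The integrand in \eqref{gain} vanishes for $r<a$.
For $r\ge a$ it equals
\[ 2\tr DF-2\tr S\big(\Id-\sqrt{\Id-F^2}\big)\ge2\tr DF-2\tr SF^2
\ge\tfrac12\|\hat D\|^2-\tr(E+E'). \]
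Since $D-\hat D=\frac12(E-E')$, it follows that $\int_a^b\E\|D\|^2\,dr/r\le2d+o(d)$. By independence,
$\E\|\Gamma-\Theta\|^2\le4\E\|D\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Let $a<1<b$. By \eqref{ode} and Lemma~\ref{lem:gamma},
\[ \int_a^b\tr\Theta_r(\Id-\Theta_r)\frac{dr}r
=\tr(\Theta_a-\Theta_b)+\int_a^b\E\|\Gamma_r-\Theta_r\|^2\frac{dr}r\le9d+o(d). \]
The nonnegative matrix $\Xi=\int_a^b\E(E_r^2+E_r)\,dr/r$ has trace $o(d)$. Since
$\Gamma^2-\Gamma\le E^2+E$, \eqref{ode} and \eqref{position} give $\Theta_r\ge\frac12\Id-\Xi$ on
$[a,1]$ and $\Id-\Theta_r\ge\frac12\Id-\Xi$ on $[1,b]$. Thus
\[ \frac12\int_a^1\tr(\Id-\Theta_r)\frac{dr}r+\frac12\int_1^b\tr\Theta_r\,\frac{dr}r\le9d+o(d). \]
By \eqref{debruijn}, this means that $-\Phi(a)-\Psi(b)\le9$.
\end{proof}

Define
\[ \eta(r)=\Phi(r)-\Phi(0+),\qquad \zeta(r)=\Psi(r)-\Psi(\infty). \]
Then $\eta(r)$ decreases to $0$ as $r\to0$, and $\zeta(r)$ decreases to $0$ as $r\to\infty$.
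For $U\in\{X,Y\}$ and $0<b<a$,
\begin{gather}
h(U_a)-h(U_b)\le\eta(a)d+o(d),\label{eta1}\\
h(U_b\mid U_a)\ge\gamma(a)-\eta(a)d-o(d),\label{eta2}\\
\E\big|\E(U_a-U\mid U_a)\big|^2\le4a\,\eta(a)d+o(d).\label{eta3}
\end{gather}
The second inequality follows from the first because $h(U_a\mid U_b)\ge\gamma(a)$. The left side of the
third is $a^2$ times the Fisher information of $U_a$. That information decreases in $a$, so it is at
most $4a^{-1}(h(U_a)-h(U_{a/2}))$.

Note that \eqref{eta1} is not asserted for $b=0$. Structure as in \eqref{example} may be present at
scales which tend to $0$ or to $\infty$ with $n$.

\section{Step Two: A common shape}

\begin{proposition}\label{prop:shape}
There are numbers $T\to\infty$ and $H\ge0$, and random vectors $\rho,K,P,Q,X^0,Y^0$, with the following
properties. The vectors $X^0,Y^0$ have the laws of $X,Y$, and $\E|K|^2=Td$. The pairs $(P,X^0)$ and
$(Q,Y^0)$ are independent given $\K=(\rho,K)$, and $K,P,Q$ are independent given $\rho$. Moreover:
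\begin{enumerate}
\item[(i)] $\E|X^0-P-K|^2+\E|Y^0-Q-K|^2=o(d)$.
\item[(ii)] $I(X^0;\rho)+I(Y^0;\rho)=o(d)$.
\item[(iii)] If $\E|Z-P|^2=O(Td)$, then $I(P;Z\mid\rho)\ge H-o(d)$. The same holds for $Q$.
\item[(iv)] For each $r>0$, $h(K_r\mid\rho)=h(X_r)-H+o(d)=\gamma(r)+\zeta(r)d+o(d)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\iota(r)=I(X;X_r)=h(X_r)-\gamma(r)$. Let $L\to\infty$ so slowly that the convergence in
\eqref{limit} is uniform on $[1,L^2]$. Take independent copies $\tilde X,\tilde Y$ of $X,Y$, and add
the \emph{same} noise to both: $\alpha=\tilde X+\sqrt L\,G$ and $\beta=\tilde Y+\sqrt L\,G$. Then
\[ h\big(\tfrac12(\alpha+\beta)\big)\ge h\big(\tfrac12\tilde X+\sqrt L\,G\big)=\iota(4L)+\gamma(L). \]
Since $\iota(L)-\iota(4L)=o(d)$, the nonnegative number $\delta d-\D(\alpha,\beta)$ is $o(d)$.
Let $T\to\infty$ so slowly that $T$ times this number is still $o(d)$, and $T/L\to0$. Put
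$H=\iota(T)$. Then
\begin{equation}\label{plateau}
\iota(L)=H+o(d),\qquad\iota(L^2)=H+o(d),\qquad\iota(r)=H+\zeta(r)d+o(d).
\end{equation}

Use Lemma~\ref{lem:loc} to pass from $(\alpha,\beta)$ to a coupling $(P,Q)$ of $X_T,Y_T$, and once more
to pass to a coupling $(X,Y)$. Each pair is drawn using only the preceding pair. The lemma gives
\begin{equation}\label{close}
\E|(X-P)-(Y-Q)|^2\le8T\big(\delta d-\D(\alpha,\beta)\big)=o(d).
\end{equation}
The law of $Q$ given $(\tilde X,\tilde Y,G)$ depends only on $\beta$, so $Q$ is independent of
$\tilde X$. The law of $X$ given $(P,Q,\tilde X)$ depends only on $P$. Hence
\[ I(X;Q)\le I(X;P,Q\mid\tilde X)=H-I(X;\tilde X). \]
Since $\E|X-\tilde X|^2=O(Ld)$, \eqref{channel} gives $\iota(L^2)\le I(X;\tilde X)+o(d)$. Therefore
$I(X;Q)=o(d)$. In the same way $I(Y;P)=o(d)$.

Let $\pi$ be the joint law of the two pairs $(P,X)$ and $(Q,Y)$. We keep only $\pi$, and reuse the
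letters. Form a Markov chain of four pairs
\[ (P,X^0),\qquad(\rho,\rho+K),\qquad(P^1,X^1),\qquad(Q,Y^0), \]
in which any two neighbors have joint law $\pi$, the second and fourth playing the role of $(Q,Y)$.
Under $\pi$, $X$ is independent of $Q$ given $P$, and $Y$ is independent of $P$ given $Q$. This gives the
stated independence properties, and shows that $\rho$ is independent of $Y^0$ given $P^1$. So
$I(Y^0;\rho)\le I(Y^0;P^1)$, and (ii) follows. Conclusion (i) follows from \eqref{close}.

Since $\E|P-X^0|^2=Td=o(Ld)$, Lemma~\ref{lem:cont}, (ii) and \eqref{plateau} give
\begin{equation}\label{PL}
I(P;P_L\mid\rho)=h(X^0_L\mid\rho)-\gamma(L)+o(d)=H+o(d).
\end{equation}
For $Z$ as in (iii), $I(P;P_L\mid Z,\rho)=o(d)$ by \eqref{channel}. This proves (iii), the argument for
$Q$ being identical.

By (ii), (i), Lemma~\ref{lem:cont} and (iii),
\[ h(X_r)=h(P+K_r\mid\rho)+o(d)\ge h(K_r\mid\rho)+H-o(d). \]
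In the other direction, $I(X^0;P,\rho)=H$, so
\[ h(K_r\mid\rho)=h(X^0_r\mid P,\rho)+o(d)\ge h(X_r)-H-o(d). \]
With \eqref{plateau}, this proves (iv).
\end{proof}

Below, (i)--(iv) always refer to this proposition.

\section{Step Three: Small doubling at coarse scales}

Let $R=P+Q$. At every fixed resolution, $R$ carries essentially no more information than $P$ does.

\begin{lemma}\label{lem:coarse}
For each $r>0$, $I(R;R_r\mid\rho)\le H+o(d)$.
\end{lemma}

\begin{proof}
Let $Z=2K_1=2K+2G$. By (i), Lemma~\ref{lem:cont}, and \eqref{upper} for the coupling $(X^0+G,Y^0+G)$,
we have $h(R+Z\mid\rho)\le h(X_1)+d\log2+o(d)$. By (iv), this says that $I(R;R+Z\mid\rho)\le H+o(d)$.
Let $L$ be as in the preceding proof. By \eqref{channel}, $I(R;R_L\mid R+Z,\rho)=o(d)$. Expanding
$I(R;R_L,R+Z\mid\rho)$ in two ways, and writing $\F=(\rho,R_L)$, we find that
\[ I(R;R_L\mid\rho)+e(R,Z\mid\F)\le H+o(d). \]
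The first term is at least $I(P;P_L\mid\rho)$. By \eqref{PL}, it therefore equals $H+o(d)$, and
$e(R,Z\mid\F)=o(d)$. It remains to show that $I(R;R_r\mid\F)=o(d)$.

Given $\F$, let $R^1,\dots,R^m$ be independent copies of $R$, independent also of $Z$. By \eqref{EPI}
and Lemma~\ref{lem:excess},
\begin{align*}
I(R;R_r\mid\F)&\le h\big(\textstyle\sum_iR^i+Z_{mr}\mid\F\big)-\gamma(mr)\\
&\le m\,e(R,Z\mid\F)+h(Z_{mr}\mid\rho)-\gamma(mr).
\end{align*}
By (iv), this is at most $\big(\zeta(1+mr/4)+2/(mr)\big)d+o(d)$. Finally, $m$ is arbitrary.
\end{proof}

\section{Step Four: Pieces at a common position}

An \emph{$X$-piece at scale $a$} is a random vector $U$ constructed as follows. Given $\K$, draw a copy
of $(P,X^0)$. Put $\alpha=X^0+\sqrt a\,G$. Then draw $U$ from the law of $X$ given $X_a=\alpha$.
Thus $(U,\alpha)$ has exactly the law of $(X,X_a)$, while $U$ lies near $P+K$. We define $Y$-pieces
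in the same way from $(Q,Y^0)$. Distinct pieces are always drawn independently given $\K$.

\begin{lemma}\label{lem:link}
Let $U$ be an $X$-piece at scale $a$ and $V$ a $Y$-piece at scale $b$. Then
\[ e(V,U\mid\K)\le\big(\eta(a)+3\sqrt{b/a}\,\big)d+o(d). \]
The same holds with $X$ and $Y$ interchanged.
\end{lemma}

\begin{proof}
Adjoin the noise $G$ used to construct $U$, and write $\F=(\K,G)$. It suffices to bound
$h(U+V\mid\F)-h(U\mid\F)$. By data processing and by adjoining $(K,G)$, we have
$I(\alpha;U\mid\F)\ge I(P;U\mid\F)\ge I(P;U\mid\rho)$. So (iii) gives
\begin{equation}\label{low}
\begin{aligned}
h(U\mid\F)&=h(U\mid\alpha)+I(\alpha;U\mid\F)\\
&\ge h(X)+\gamma(a)-h(X_a)+H-o(d).
\end{aligned}
\end{equation}

Let $\ell=R_b+2K+\sqrt a\,G$, where $R=P+Q$ is formed from the copies used for $U$ and $V$.
By (i), $(\E|\ell-U-V|^2)^{1/2}\le(\sqrt a+3\sqrt b+o(1))\sqrt d$. By (iii) and (iv),
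\[ h(\ell)\ge h(P+2K_{a/4}\mid\rho)\ge h(X_{a/4})+d\log2-o(d). \]
Thus \eqref{bayes}, \eqref{upper} and \eqref{maxent} give
\[ h(U+V\mid\ell)\le h(X)+\gamma(a)+3d\sqrt{b/a}-h(X_{a/4})+o(d). \]
On the other hand, $I(U+V;\ell\mid\F)\le I(R;R_b\mid\rho)\le H+o(d)$ by Lemma~\ref{lem:coarse}.
The sum of these two bounds majorizes $h(U+V\mid\F)$. Subtract \eqref{low} and use \eqref{eta1}.
The argument is unchanged when $X$ and $Y$ are interchanged.
\end{proof}

We can now pass from sums to differences.

\begin{lemma}\label{lem:diff}
Let $0<\theta<1$. If $U$ is an $X$-piece at scale $a$ and $V$ is a $Y$-piece at scale $\theta^6a$, then
\[ I(V;U-V\mid\K)\le(3\eta(a)+9\theta)d+o(d). \]
\end{lemma}

\begin{proof}
Let $U'$ be an $X$-piece at scale $\theta^4a$ and $V'$ a $Y$-piece at scale $\theta^2a$.
By Lemma~\ref{lem:excess},
\[ e(-V,U\mid\K)\le e(V,U'\mid\K)+e(U',V'\mid\K)+e(V',U\mid\K). \]
Apply Lemma~\ref{lem:link} to each term.
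\end{proof}

This aligns $X$ with $Y$ at each position $K$ separately. The translation could still depend on $K$,
through shifts too small to be seen at any fixed resolution. The next two steps supply what is needed to
exclude this.

\section{Step Five: Small pieces are almost periods}

Each of $U,V$ in the next lemma may have either of the laws of $X$ and $Y$.

\begin{lemma}\label{lem:small}
There is a function $\sigma$ with $\lim_{s\to0}\sigma(s)=0$ such that for independent $U,V$,
\[ e(V,U\mid V_s)\le\sigma(s)d+o(d). \]
\end{lemma}

\begin{proof}
We join two independent positions by $N$ small rotations, each of which costs only $O(d/N^2)$.
The entropy estimate for one rotation follows Rioul \cite{rioul}.

Let $N\ge2$ be even or odd as needed, and take laws $\mu_0,\dots,\mu_N$ which alternate between those
of $X$ and $Y$, beginning with that of $V$ and ending with that of $U$. Put $s_i=sN^{4i}$. Let $T_i$ be
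the increasing triangular (Knothe) map from the standard Gaussian law to $\mu_i*N(0,s_i\Id)$. With
$\varphi=\pi/(4N)$, define
\[ \alpha^i=T_i\big(G\cos2i\varphi+G'\sin2i\varphi\big),\qquad0\le i\le N. \]
Then $\alpha^0$ and $\alpha^N$ are independent. The arguments of $T_i$ and $T_{i+1}$ have the form
$Z\cos\varphi\mp Z'\sin\varphi$, with $Z,Z'$ independent standard Gaussians. For fixed $Z'$, the map
$Z\mapsto\alpha^i+\alpha^{i+1}$ is increasing and triangular. Its Jacobian is at least
$(2\cos\varphi)^d(\det\nabla T_i\,\det\nabla T_{i+1})^{1/2}$, by the arithmetic-geometric mean
inequality. Changing variables gives
\begin{align*}
h(\alpha^i+\alpha^{i+1})&\ge\tfrac12h(\alpha^i)+\tfrac12h(\alpha^{i+1})+d\log(2\cos\varphi)\\
&\ge h(X_{s_i})+d\log2-dN^{-2}-o(d).
\end{align*}

Given $\F=(\alpha^0,\dots,\alpha^N)$, draw $U^0,\dots,U^N$ independently, each $U^i$ using only
$\alpha^i$, so that $U^i$ has law $\mu_i$ and $\alpha^i=U^i_{s_i}$. By \eqref{maxent},
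$\alpha^i+\alpha^{i+1}-U^i-U^{i+1}$ has entropy at most $\gamma(s_{i+1})+dN^{-2}$. Therefore
\eqref{bayes} and \eqref{upper} give
\begin{align*}
h(U^i+U^{i+1}\mid\F)&\le h(X)+\gamma(s_{i+1})-h(X_{s_i})+2dN^{-2}+o(d),\\
h(U^{i+1}\mid\F)&=h(X)+\gamma(s_{i+1})-h(X_{s_{i+1}})+o(d).
\end{align*}
Subtract, and sum over $i$. By Lemma~\ref{lem:excess} and \eqref{eta1},
\[ e(U^0,U^N\mid\alpha^0,\alpha^N)=e(U^0,U^N\mid\F)\le\big(\eta(sN^{4N})+2/N\big)d+o(d). \]
The pairs $(U^0,\alpha^0)$ and $(U^N,\alpha^N)$ are independent. So by adjoining $\alpha^N$, the left side
majorizes $e(V,U\mid V_s)$. To finish, let $N$ tend to infinity sufficiently slowly as $s\to0$.
\end{proof}

\section{Step Six: Large pieces preserve the fine structure}

Fix $c>0$ and $m\ge1$. Let $\bY=(Y^1,\dots,Y^m)$ consist of independent copies of $Y$, and put
\[ W=Y^1+\dots+Y^m,\qquad\omega=\bY_c. \]
Given $\omega$, the vector $W$ has variance about $mc$ in each coordinate. We will take $mc$ large, so
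that $W$ blurs the shape $K$. Nevertheless, adding $W$ does not disturb the fine structure of $X$ or $Y$.
The proof examines the fibers of a sum of independent copies, a device used in \cite{GGMT}.

\begin{lemma}\label{lem:large}
Let $U$ be a copy of $X$ or of $Y$, independent of $(\bY,\omega)$, and let $\Lambda=U+W$. Then for all
$a,s>0$,
\[ I(\bY;\Lambda\mid\Lambda_a,\omega)\le\big(m\sigma(s)+8c\,\eta(a)/s\big)d+o(d). \]
\end{lemma}

\begin{proof}
Write
\[ Z=(\Lambda,\bY),\qquad\ell=(\Lambda_a,\omega),\qquad\ell-Z=(\xi,\chi). \]
Define $Z'=(\Lambda',\bX)$ and $\ell',\xi',\chi'$ in the same way, with the laws of $X$ and $Y$
interchanged everywhere. The map $(U,\bY)\mapsto Z$ is linear with determinant one. By subadditivity
of entropy, $\D^*(Z,Z')\le(m+1)\delta d$.

Construct a coupling in three stages. First couple $\ell,\ell'$ optimally. Given these, draw $\Lambda$
and $\Lambda'$ \emph{independently}, from their laws given $\ell$ and $\ell'$ respectively. Finally,
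couple the law of $\bY$ given $(\ell,\Lambda)$ optimally with the law of $\bX$ given $(\ell',\Lambda')$.
Let bars denote midpoints. Using the chain rule, with \eqref{EPI} for the second stage and
\eqref{mccann} for the third,
\[ h(\bar Z\mid\ell,\ell')\ge\tfrac12h(Z\mid\ell)+\tfrac12h(Z'\mid\ell')-\tfrac d2\log2. \]
By \eqref{bayes}, the left side is at most $h(\bar Z)+h(\bar\xi)+h(\bar\chi)-h(\bar\ell)$. Also
$h(Z\mid\ell)=h(Z)+\gamma(a)+m\gamma(c)-h(\ell)$, and likewise with primes. Since
$\D(\ell,\ell')\ge0$, we obtain from \eqref{maxent}
\begin{align*}
(m+1)\delta d&\ge\gamma(a/2)-h(\bar\xi)+m\gamma(c)-h(\bar\chi)\\
&\ge-\frac{\E\langle\xi,\xi'\rangle}{2a}+\frac{\E|\chi-\chi'|^2}{8c}.
\end{align*}
By conditional independence,
$\E\langle\xi,\xi'\rangle=\E\langle\E(\xi\mid\ell),\E(\xi'\mid\ell')\rangle$. Now $\ell$ is a function of
$U+\xi$ and of $(\bY,\omega)$, and the latter pair is independent of $(U,\xi)$. Thus
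$\E|\E(\xi\mid\ell)|^2\le\E|\E(\xi\mid U+\xi)|^2$, and likewise with primes. By \eqref{eta3},
\[ \E|\chi-\chi'|^2\le16c\,\eta(a)d+o(d). \]

By construction, $\chi'$ is independent of $\Lambda$ given $\ell$. Adjoin $\chi'$, and apply
\eqref{channel} with $\omega-\chi'$ as the approximation to $\bY=\omega-\chi$. This gives
\[ I(\bY_s;\Lambda\mid\ell)\le8c\,\eta(a)d/s+o(d). \]
Given $\bY_s$, the variables $\omega,\bY,\Lambda,\Lambda_a$ form a Markov chain. So by
Lemmas~\ref{lem:excess} and~\ref{lem:small},
\[ I(\bY;\Lambda\mid\ell,\bY_s)\le I(\bY;\Lambda\mid\bY_s)=e(W,U\mid\bY_s)\le m\sigma(s)d+o(d). \]
Adding the last two inequalities proves the lemma.
\end{proof}

\section{Step Seven: The translation}

Let $b=\theta^6a$, where $0<\theta<1$ and $a<\min(c,1)$. Let $U$ be an $X$-piece at scale $a$ and $V$ a
$Y$-piece at scale $b$, drawn from
\[ \alpha=X^0+\sqrt a\,G\quad\text{and}\quad\beta=Y^0+\sqrt b\,G' \]
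respectively. Then $(U,V)$ is a coupling of $X$ and $Y$.

\begin{lemma}\label{lem:position}
For all $r\ge1$, $m\ge1$ and $s>0$,
\[ \frac{I(K;U-V\mid\rho)}d\le\eta(c)+\zeta(r)+\frac r{2mc}+\theta
+2m\sigma(s)+\frac{16c\,\eta(a)}s+o(1). \]
\end{lemma}

\begin{proof}
Take $\bY,W,\omega$ as in Step Six, independent of everything else. Put
\[ \Lambda=U+W,\qquad\Lambda'=V+W,\qquad\ell=\alpha+W,\qquad\ell'=\beta+W, \]
and $\cR=(\rho,P,Q,\omega)$. Adjoining $(P,Q,\omega)$ and using $U-V=\Lambda-\Lambda'$, we get
\begin{equation}\label{three}
\begin{aligned}
I(K;U-V\mid\rho)\le{}&I(K;\ell'\mid\cR)+I(K;\ell-\ell'\mid\ell',\cR)\\
&+I(K;\Lambda,\Lambda'\mid\ell,\ell',\cR).
\end{aligned}
\end{equation}

The first term is small because $W$ blurs $K$. By \eqref{EPI} and \eqref{eta2},
\[ h(\ell'\mid K,\cR)\ge h(W_b\mid\omega)\ge\tfrac d2\log m+h(Y_{b/m}\mid Y_c)
\ge\gamma(mc)-\eta(c)d-o(d). \]
By (i), Lemmas~\ref{lem:cont} and~\ref{lem:excess}, \eqref{maxent} and (iv),
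\begin{align*}
h(\ell'\mid\cR)&\le h(K+W_r\mid\rho,\omega)+o(d)\\
&\le h(W_r\mid\omega)+h(K_r\mid\rho)-\gamma(r)+o(d)\\
&\le\gamma(mc+r)+\zeta(r)d+o(d).
\end{align*}
So the first term is at most $\big(\eta(c)+\zeta(r)+r/(2mc)\big)d+o(d)$.

For the second term, $\ell-\ell'=(X^0-\beta)+\sqrt a\,G$, and $\E|X^0-\beta-(P-Q)|^2=bd+o(d)$ by (i).
By \eqref{channel}, this term is at most $bd/(2a)+o(d)\le\theta d+o(d)$.

Given $(K,\cR,\alpha,\beta,\bY)$, the vectors $U,V$ are independent, with laws depending only on $\alpha$
and on $\beta$ respectively. Hence the third term in \eqref{three} is at most
\begin{multline*}
h(\Lambda\mid\ell,\omega)-h(U\mid\alpha)+h(\Lambda'\mid\ell',\omega)-h(V\mid\beta)\\
=I(\bY;\Lambda\mid\ell,\omega)+I(\bY;\Lambda'\mid\ell',\omega).
\end{multline*}
The pairs $(U,\alpha)$ and $(V,\beta)$ have the laws of $(X,X_a)$ and $(Y,Y_b)$. So Lemma~\ref{lem:large}
applies to both summands, and $\eta(b)\le\eta(a)$.
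\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:ent}]
By the chain rule,
\[ I(V;U-V)\le I(V;\rho)+I(K;U-V\mid\rho)+I(V;U-V\mid\K). \]
The first term is at most $I(Y^0;\rho)=o(d)$. Lemmas~\ref{lem:position} and~\ref{lem:diff} bound the
others, so
\begin{multline*}
\limsup_{n\to\infty}\frac{I(V;U-V)}d\\
\le\eta(c)+\zeta(r)+\frac r{2mc}+2m\sigma(s)+10\theta+\Big(3+\frac{16c}s\Big)\eta(a).
\end{multline*}
Choose $c$ small, $r$ large, $m$ large, $s$ small, $\theta$ small and $a$ small, in this order, so that each
of the six terms is less than $\eps/6$. For large $n$, the coupling $(U,V)$ then satisfies
$I(V;U-V)<\eps d$, contrary to the choice of the sequence. This proves Theorem~\ref{thm:ent}, and with it
Theorems~\ref{thm:PL} and~\ref{thm:sets}.
\end{proof}

\end{document}
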